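\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}
\title{Sharp trilinear smoothing for curved webs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

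\begin{document}

\begin{abstract}
We find the optimal order of smoothing, for all Lebesgue exponents, in the trilinear inequality of Bourgain and Christ for planar $3$-webs with non-vanishing curvature. We also show that the optimal decay exponent of Christ's trilinear oscillatory form on $\R^3$ is $5/6$ for non-degenerate phases.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper uses the Furstenberg set theorem for transversal families \cite{OPY} to find the optimal exponents in two trilinear inequalities. The first is the \emph{smoothing inequality} for planar $3$-webs. The second concerns oscillatory integrals on $\R^3$, and is stated in Section \ref{s:osc}.

Let $\eta\in C_c^\infty(\R^2)$. Let $\varphi_1,\varphi_2,\varphi_3$ be smooth real functions near $\spt\eta$ whose gradients are pairwise linearly independent at every point. Their level curves form a \emph{$3$-web}. Put
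\[ \Lambda(f_1,f_2,f_3):=\int_{\R^2}f_1(\varphi_1(z))f_2(\varphi_2(z))f_3(\varphi_3(z))\,\eta(z)\,dz. \]
A smoothing inequality of order $\sigma$ is an estimate
\begin{equation}\label{smoothing}
|\Lambda(f_1,f_2,f_3)|\le C\lambda^{-\sigma}\prod_{k=1}^3\|f_k\|_{L^{p_k}},\qquad \lambda\ge1,\quad \spt\hat f_3\cap(-\lambda,\lambda)=\emptyset.
\end{equation}
Exponentials show that the linear web $(x,y,x+y)$ has no smoothing. The following result from \cite{Chr} says that this is the only obstruction.

\begin{thm}[Christ '20]\label{t:christ}
Assume that the web is real analytic, and that it is not equivalent to the linear web on any open set. Then \eqref{smoothing} holds with $p_1=p_2=p_3=2$ for some $\sigma>0$.
\end{thm}

The pointwise measure of non-linearity is the Blaschke curvature.

\begin{definition}[Curved web]\label{d:curved}
Use $(x,y)=(\varphi_1,\varphi_2)$ as local coordinates, and write $\varphi=\varphi_3$. The web is \emph{curved} if $\partial_x\partial_y\log|\varphi_x/\varphi_y|\neq0$ on $\spt\eta$.
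\end{definition}

\begin{ex}
For the web $(x,x+t,x+t^2)$, the expression in Definition \ref{d:curved} equals $(4t-1)t^{-2}(1-2t)^{-2}$. So this web is curved if $\spt\eta$ avoids $t\in\{0,\frac14,\frac12\}$. Here smoothing was discovered by Bourgain \cite{Bou}, in the proof of his non-linear Roth theorem.
\end{ex}

Our main theorem gives the best order for every curved web.

\begin{thm}\label{t:main}
Assume that the web is curved and $\eta\not\equiv0$. For $p_1,p_2,p_3\in[1,\infty]$, let
\[ \sigma_0:=\min\Big\{\frac13,\ \frac13\Big(2-\sum_k\frac1{p_k}\Big),\ \frac12\Big(1-\max_k\frac1{p_k}\Big)\Big\}. \]
Then \eqref{smoothing} holds for all $0<\sigma<\sigma_0$, and fails for all $\sigma>\sigma_0$. In particular, it holds on $L^3\times L^3\times L^3$ for all $\sigma<\frac13$.
\end{thm}

\begin{remark}
The role of web curvature was found by Joly, M\'etivier, and Rauch \cite{JMR}. Smoothing inequalities with small exponents have many uses, see for example \cite{CLS,CDR}. For the related forms of Christ, Li, Tao, and Thiele \cite{CLTT}, the $TT^*$ method gives the exponent $\frac16$ on $L^2$ \cite{Li,Xiao} and $\frac14$ on $L^\infty$ \cite{GX}. The substance of Theorem \ref{t:main} is therefore the range $\sigma>\frac14$, where we know of no earlier result for any curved web. We do not decide the case $\sigma=\sigma_0$, and we do not treat zeros of the curvature.
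\end{remark}

\subsection{Proof outline and structure of the paper}
Write $r:=\lambda^{-1/3}$ throughout. On an $r$-square, $\Lambda$ only sees how the functions $f_k$ correlate with quadratic phases. Such a correlation occupies an $r\times r^2$ rectangle in the time-frequency plane of $f_k$, with frequency measured in units of $\lambda$. A point in one of these planes interacts with a curve in another. The curvature of the web says precisely that these curves form a transversal family in the sense of Orponen, Py\"or\"al\"a, and Yi \cite{OPY}. Their key observation is that transversality survives both rescalings of a point-curve configuration. This makes the Furstenberg set theorem \cite{OS,RW,OPY} available in a two-parameter family of boxes.

We also use the two-ends form of the theorem in \cite{OPY}, due to O'Regan, Wu, and Yi \cite{OWY}. Combining two-ends estimates with wave packets is an idea of Wang and Wu \cite{WW}, and Cohen and Dyatlov \cite{CD} have applied \cite{OWY} to the fractal uncertainty principle. In our problem the two-ends estimate is not enough. The time-frequency plane has no ``points'' below the scale $r^{3/2}$, and we must reach the thickness $r^2$.

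However, a short window of scales inside any box is still a Furstenberg configuration. Applying \cite{OPY} in every window shows that three density functions on the set of scales have no zero-sum triples (Proposition \ref{p:local}). Mann's theorem on Schnirelmann density then selects a thickness at which the two-ends estimate gives the sharp bound. Our boxes and their branching function are modelled on those of Cohen, Pohoata, and Zakharov \cite{CPZ}. The use of short windows is in the spirit of the local entropy averages of Hochman and Shmerkin \cite{HS}.

Section \ref{s:prelim} collects the tools. Sections \ref{s:packets}--\ref{s:end} prove the bilinear Theorem \ref{t:bilinear}, from which everything else follows. Section \ref{s:proofOsc} treats the oscillatory integrals, and Appendix \ref{app} contains the additive combinatorics.

\subsection{A bilinear version of Theorem \ref{t:main}}
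We call $(x,\xi,s)\in\R^3$ a \emph{jet}. For $\rho>0$, let $\|\chi\|_\rho^2:=\rho^{-1}\|\chi\|_2^2+\rho\|\chi'\|_2^2$, and define
\[ U_\rho f(x,\xi,s):=\sup_\chi\Big|\int f(x+t)\chi(t)e^{-i\lambda(\xi t+st^2/2)}\,dt\Big|. \]
The supremum is over $\chi\in H^1(\R)$ with $\spt\chi\subset[-\rho,\rho]$ and $\|\chi\|_\rho\le1$.

\begin{definition}[Contact pair]
Let $K\subset\R^3$ be compact. Let $\kappa_k=(x_k,\xi_k,s_k)$, $k=1,2$, be smooth local diffeomorphisms from a neighbourhood of $K$ to $\R^3$. They form a \emph{contact pair} if the forms $\vartheta_k:=d\xi_k-s_k\,dx_k$ have the same kernel, and $dx_1\wedge dx_2\wedge\vartheta_1$ never vanishes.
\end{definition}

\begin{thm}\label{t:bilinear}
Let $\kappa_1,\kappa_2$ be a contact pair, let $\|f_k\|_{L^3}\le1$, and write $V_k:=(U_rf_k)\circ\kappa_k$. Then, for all $\epsilon>0$ and $\lambda\ge1$,
\[ \int_KV_1V_2\min\{V_1,V_2\}\lesssim_\epsilon\lambda^{-2+\epsilon}. \]
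\end{thm}

Suppose that any two of $\kappa_1,\kappa_2,\kappa_3$ form a contact pair. By considering the two largest of the numbers $V_k/\|f_k\|_3$ at each point, we infer that
\begin{equation}\label{trilinear}
\int_KV_1V_2V_3\lesssim_\epsilon\lambda^{-2+\epsilon}\|f_1\|_3\|f_2\|_3\|f_3\|_3.
\end{equation}
We will pair this with the following fact, proved by expanding $\mathbf a$ in a Fourier series. If $\mathbf a$ is supported in $[-\frac12,\frac12]^m$ and has bounded derivatives of all orders, then
\begin{equation}\label{product}
\Big|\int_{\R^m}\mathbf a(t/r)\prod_{k=1}^mf_k(x_k+t_k)e^{-i\lambda(\xi_kt_k+s_kt_k^2/2)}\,dt\Big|\lesssim\prod_{k=1}^mU_rf_k(x_k,\xi_k,s_k).
\end{equation}

\subsection{From Theorem \ref{t:bilinear} to Theorem \ref{t:main}}\label{s:deduction}
After a partition of unity, we use the coordinates $z=(x,y)$ of Definition \ref{d:curved}. Let $g:=\varphi_{xy}/(\varphi_x\varphi_y)$, so that $\partial_x\partial_y\log|\varphi_x/\varphi_y|=\varphi_yg_x-\varphi_xg_y$. For $w=(z,\zeta)$ with $\frac12\le|\zeta|\le5$, put
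\begin{gather*}
\kappa_1:=(x,-\zeta\varphi_x,\zeta g\varphi_x^2-\zeta\varphi_{xx}),\qquad
\kappa_2:=(y,-\zeta\varphi_y,\zeta g\varphi_y^2-\zeta\varphi_{yy}),\\
\kappa_3:=(\varphi,\zeta,-\zeta g).
\end{gather*}
Then $\vartheta_1=-\varphi_x\vartheta_3$ and $\vartheta_2=-\varphi_y\vartheta_3$. Since the web is curved, $\kappa_3$ is a local diffeomorphism. So are $\kappa_1$ and $\kappa_2$, because $\vartheta_k\wedge d\vartheta_k=\pm dx_k\wedge d\xi_k\wedge ds_k$. Hence any two of the maps form a contact pair. With $t_k:=\varphi_k(z')-\varphi_k(z)$, Taylor's formula gives
\begin{equation}\label{resonance}
\sum_{k=1}^3\big(\xi_kt_k+\tfrac12s_kt_k^2\big)=O(|z'-z|^3).
\end{equation}

Assume first that $\lambda$ is large and $\spt\hat f_3\subset\{\lambda\le|\xi|\le4\lambda\}$. Insert $1=r^{-2}\int\psi((z'-z)/r)\,dz$ into the $z'$-integral defining $\Lambda$. Here $\psi$ is a bump whose support is so small that $|t_k|\le r/2$. For fixed $z$, cut off $f_3(x_3+t)$ smoothly to $|t|\le r$, and apply Fourier inversion in the variable $t-g(z)t^2/2$. This gives
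\[ f_3(x_3+t)=\lambda\int c(z,\zeta)e^{i\lambda(\xi_3t+s_3t^2/2)}\,d\zeta,\qquad|t|\le r/2, \]
with $|c|\lesssim V_3$. By non-stationary phase, the range $|\zeta|\notin[\frac12,5]$ contributes $O(\lambda^{-10}\|f_3\|_3)$. For the other $\zeta$, the $z'$-integral is $\lesssim V_1V_2$ by \eqref{resonance} and \eqref{product}. Up to the negligible term, \eqref{trilinear} now yields
\begin{equation}\label{L3}
|\Lambda|\lesssim\lambda r^{-2}\int_KV_1V_2V_3\lesssim_\epsilon\lambda^{-1/3+\epsilon}\prod_k\|f_k\|_3.
\end{equation}

The form $\Lambda$ is bounded on $L^1\times L^1\times L^\infty$ and its permutations. It is therefore bounded on $\prod_kL^{1/\tau_k}$ whenever $\tau_k\in[0,1]$ and $\sum\tau_k\le2$. For $0<\sigma_0<\frac13$, the numbers $\tau_k:=(1/p_k-\sigma_0)_+/(1-3\sigma_0)$ have these properties. Compose the third entry of $\Lambda$ with a Littlewood--Paley projection, and interpolate with \eqref{L3}, giving it the weight $3\sigma_0$. We obtain the bound $\lambda^{-\sigma_0+\epsilon}$ with the Lebesgue exponents $\min\{p_k,1/\sigma_0\}$. For $\sigma_0=\frac13$ this is \eqref{L3} itself. Only the values of $f_k$ on a bounded interval matter, up to rapidly decaying tails, so the exponents can be raised to $p_k$. Summing over dyadic frequencies proves \eqref{smoothing} for $0<\sigma<\sigma_0$.

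Three examples show that $\sigma\le\sigma_0$ is necessary. Fix $w$ with $\eta(z)\neq0$ and $\zeta=2$. In each example $\hat f_3$ is rapidly decaying near $[-\lambda,\lambda]$, so that part can be removed.
\begin{enumerate}
\item Let $f_k(x_k+t)=\chi(t/r)e^{i\lambda(\xi_kt+s_kt^2/2)}$, where $\chi\ge0$ is a bump with small support. By \eqref{resonance}, $|\Lambda|\gtrsim r^2$. Hence $3\sigma\le2-\sum1/p_k$.
\item Take $\sim1/r$ copies of (1) along a segment transverse to the web, with disjoint supports for each $k$. Normalise each copy so that $\Lambda>0$. Multiply the functions of the $j$th copy by $\varepsilon_j$, $\varepsilon_j'$, $\varepsilon_j\varepsilon_j'$, where $\varepsilon_j,\varepsilon_j'$ are independent random signs, and sum over $j$. The sums are bounded, and the expectation of $\Lambda$ is $\gtrsim r$. Hence $\sigma\le\frac13$.
\item Fix $k$, and consider the curve through $w$ on which $(x_k,\xi_k)$ is constant. On it, $\xi_l=\Phi_l'(x_l)$ for $l\neq k$, with $\Phi_l$ smooth. Put $\Phi_k(x):=\xi_kx$. The gradient of $\sum_l\Phi_l\circ\varphi_l$ vanishes on $\{\varphi_k=x_k\}$. Let $f_l=e^{i\lambda\Phi_l}$, cut off smoothly to a short fixed interval if $l\neq k$, and to an interval of length $c\lambda^{-1/2}$ if $l=k$. Then $|\Lambda|\gtrsim\lambda^{-1/2}$. Hence $2\sigma\le1-1/p_k$.
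\end{enumerate}

\subsection{An application to oscillatory integrals}\label{s:osc}
For a smooth real phase $\phi$ and $\eta\in C_c^\infty(\R^3)$, let
\[ T_\lambda(f_1,f_2,f_3):=\int_{\R^3}e^{i\lambda\phi(x)}f_1(x_1)f_2(x_2)f_3(x_3)\,\eta(x)\,dx. \]
Christ \cite[Question 1.1]{Chr} asked for which $\gamma$ one has $|T_\lambda|\lesssim\lambda^{-\gamma}\prod\|f_k\|_\infty$ near a given point. Assume that $\phi_{12}\phi_{13}\phi_{23}\neq0$ on $\spt\eta$. Then $\gamma=\frac12$ follows from H\"ormander's theorem \cite{Hor}. Christ's main theorem \cite[Theorem 4.1]{Chr} gives some $\gamma>\frac12$ for analytic phases which are not \emph{rank one degenerate}. This means that no phase $\phi-\sum h_k(x_k)$ has a hypersurface of critical points. We call $\phi$ \emph{non-degenerate} if
\[ \vartheta\wedge d\vartheta\neq0\text{ on }\spt\eta,\qquad\text{where}\quad\vartheta:=\frac{dx_1}{\phi_{23}}+\frac{dx_2}{\phi_{13}}+\frac{dx_3}{\phi_{12}}. \]
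An example, for $x_1>-1$, is $\phi=x_1x_2+x_2x_3+x_3x_1+\frac12x_1^2x_2$.

\begin{thm}\label{t:osc}
Let $\phi$ be non-degenerate, let $\eta\not\equiv0$, and let $p\in[\frac32,\infty]$. Put $\gamma_0:=\min\{\frac56,\frac76-\frac1p\}$. Then the inequality
\[ |T_\lambda(f_1,f_2,f_3)|\le C\lambda^{-\gamma}\prod_{k=1}^3\|f_k\|_{L^p},\qquad\lambda\ge1, \]
holds for all $\gamma<\gamma_0$, and fails for all $\gamma>\gamma_0$.
\end{thm}

Every phase in \cite[Theorem 4.1]{Chr} is non-degenerate outside a proper analytic subset, see Remark \ref{r:generic}. At all points outside that subset, the supremum of the exponents in Christ's question is therefore $\frac56$.

\section{Preliminaries}\label{s:prelim}

\subsection*{Notation and terminology}
Implicit constants may depend on the contact pair. We write $A\lessapprox B$ if $A\le\lambda^{o(1)}B$ as $\lambda\to\infty$, and $A\approx B$ if $A\lessapprox B\lessapprox A$. The $\delta$-covering number of $S$ is $|S|_\delta$. A non-empty set $S$ is a \emph{$(\delta,s,C)$-set} if $|S\cap B(x,\rho)|_\delta\le C\rho^s|S|_\delta$ for $\delta\le\rho\le1$. It is a \emph{Katz--Tao $(\delta,1)$-set} if it is $\delta$-separated and $|S\cap B(x,\rho)|\lesssim\rho/\delta$ for $\rho\ge\delta$.

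\subsection{Transversal families}
Following \cite{OPY}, a family $\cF\subset C^2([-2,2])$ is \emph{transversal with constant $\mathfrak T$} if
\[ |g(u)-\tilde g(u)|+|g'(u)-\tilde g'(u)|\ge\mathfrak T^{-1}\|g-\tilde g\|_{C^2},\qquad g,\tilde g\in\cF,\ u\in[-2,2]. \]
In the next two theorems, $\cF$ is such a family in the unit ball of $C^2$. For $g\in\cF$, the set $\cP(g)$ consists of dyadic $\delta$-squares in $[-1,1]^2$ which meet the graph of $g$, and $\cP:=\bigcup_g\cP(g)$. The scale $\delta$ is small in terms of all the other parameters except $M$.

\begin{thm}[{\cite[Theorem 1.11]{OPY}}]\label{t:furstenberg}
Given $s\in(0,1]$, $t\in[0,2]$, $\mathfrak T$, and $\epsilon>0$, there is $\epsilon'>0$ with the following property. If $\cF$ is a $(\delta,t,\delta^{-\epsilon'})$-set, and every $\cP(g)$ is a $(\delta,s,\delta^{-\epsilon'})$-set, then $|\cP|\ge\delta^{\epsilon-s-\min\{t,(s+t)/2,1\}}$.
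\end{thm}

\begin{thm}[{\cite[Theorem 3.1]{OWY} with $t=1$}]\label{t:twoends}
Let $\epsilon>0$ and $0<\epsilon_2<\epsilon_1<1$. Assume that $\cF$ is a Katz--Tao $(\delta,1)$-set. Assume that $|\cP(g)|\ge M$ for all $g\in\cF$, and that no ball of radius $\delta^{\epsilon_1}$ meets more than $\delta^{\epsilon_2}|\cP(g)|$ squares of $\cP(g)$. Then $|\cP|\ge\delta^{\epsilon+\epsilon_1/2}\delta^{1/2}M^{3/2}|\cF|$.
\end{thm}

\subsection{Boxes}
Fix a contact pair, and write $\pi_k:=(x_k,\xi_k)$. By compactness, we may assume that $K$ is so small that $\kappa_1$, $\kappa_2$, $(\pi_1,x_2)$, and $(\pi_2,x_1)$ are bi-Lipschitz coordinates on a much larger ball. Then $\xi_1=G(x_1,\pi_2)$ for a smooth function $G$. Along the fibres of $\pi_2$ we have $\vartheta_2=0$, hence $\vartheta_1=0$. This means that $\partial_{x_1}G=s_1$. Consequently,
\begin{equation}\label{transversal}
\pi_2\mapsto(G,\partial_{x_1}G)(x_1,\pi_2)\quad\text{is bi-Lipschitz for every }x_1.
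\end{equation}

Put $F(\pi_1,\pi_2):=\xi_1-G(x_1,\pi_2)$, viewed as a function of four independent variables. Since $\vartheta_1\neq0$ is a multiple of $\vartheta_2$, we have $\partial_{\xi_2}F\neq0$. Exchanging the indices $1$ and $2$ thus multiplies $F$ by a non-vanishing function, and everything below is symmetric in the two indices. For arbitrary arguments,
\begin{equation}\label{fourpoint}
F(\pi_1',\pi_2')-F(\pi_1',\pi_2)-F(\pi_1,\pi_2')+F(\pi_1,\pi_2)=O(|\pi_1-\pi_1'||\pi_2-\pi_2'|).
\end{equation}

Let $0\le a,b\le c\le a+b$. We say that $w$ and $w'$ are \emph{$(a,b,c)$-close} if
\[ |x_2-x_2'|\lesssim r^a,\qquad|x_1-x_1'|\lesssim r^b,\qquad|F(\pi_1',\pi_2)|\lesssim r^c. \]
Here primes denote evaluation at $w'$. For such points, $|\pi_1-\pi_1'|\lesssim r^b$ and $|\pi_2-\pi_2'|\lesssim r^a$. By \eqref{fourpoint}, closeness is symmetric and transitive up to constants. If $a\le b$, then Taylor's formula shows that it is equivalent to
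\begin{equation}\label{straight}
|s_1-s_1'|\lesssim r^a,\qquad|x_1-x_1'|\lesssim r^b,\qquad|\xi_1'-\xi_1-s_1(x_1'-x_1)|\lesssim r^c.
\end{equation}

\begin{definition}[Boxes]
For $a\le b$, let $\cB(a,b,c)$ be the partition according to the values of $s^\circ:=r^a\lfloor r^{-a}s_1\rfloor$, $\lfloor r^{-b}x_1\rfloor$, and $\lfloor r^{-c}(\xi_1-s^\circ x_1)\rfloor$. For $a>b$, use $\kappa_2$ and exchange $a$ and $b$. We omit $c$ from the notation if $c=a+b$. The partition according to $\lfloor r^{-t}x_k\rfloor$ is denoted by $\cI_k(t)$.
\end{definition}

Points in one box are close, and the points close to a given point meet $O(1)$ boxes. We say that one partition \emph{determines} another if each class of the first meets $O(1)$ classes of the second. Thus $\cB(a,b,c)$ determines $\cI_2(a)$ and $\cI_1(b)$, and
\begin{equation}\label{determine}
\cI_2(a)\vee\cI_1(b)\vee\cB(a',b',c')\ \text{ determines }\ \cB(a,b,c),\qquad c'\ge c.
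\end{equation}
The next lemma composes the two rescalings of \cite[Section 2.2]{OPY}.

\begin{lemma}\label{l:rescale}
Fix $w_0$, with coordinates $x_1^0$ and $\pi_2^0$. For points $w$ which are $(a,b)$-close to $w_0$, put
\begin{align*}
g_w(u)&:=r^{-a-b}\big[G(x_1^0+r^bu,\pi_2)-G(x_1^0+r^bu,\pi_2^0)\big],\\
z_w&:=\big(r^{-b}(x_1-x_1^0),\,r^{-a-b}F(\pi_1,\pi_2^0)\big).
\end{align*}
The functions $g_w$ form a bounded transversal family, uniformly in $a,b,\lambda$, and
\begin{equation}\label{distance}
\|g_w-g_{w'}\|_{C^2}\sim r^{-a}|x_2-x_2'|+|g_w(0)-g_{w'}(0)|.
\end{equation}
The vertical distance from $z_{w'}$ to the graph of $g_w$ is $r^{-a-b}|F(\pi_1',\pi_2)|$. The points $w,w'$ are $(a+t,b)$-close if and only if $\|g_w-g_{w'}\|_{C^2}\lesssim r^t$. They are $(a,b+t)$-close if and only if $|z_w-z_{w'}|\lesssim r^t$.
\end{lemma}

\begin{proof}
Let $g:=g_w-g_{w'}$ and $d:=r^{-a}|\pi_2-\pi_2'|$. Then $|g'|+|g''|\lesssim d$, while $|g|+|g'|\gtrsim d$ everywhere by \eqref{transversal}. Hence $\|g\|_{C^2}\sim d+|g(u)|\sim|g(u)|+|g'(u)|$ for every $u$. This proves transversality and the criterion for $(a+t,b)$-closeness. It also gives \eqref{distance}, since $\partial_{\xi_2}G\neq0$. The vertical distance is read from the definitions. The last claim follows from \eqref{fourpoint} applied to $\pi_1,\pi_1',\pi_2,\pi_2^0$.
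\end{proof}

Constant dilations of the two axes bring these objects into the normalisation of Theorems \ref{t:furstenberg} and \ref{t:twoends}. We will do this without comment.

\subsection{Zero-sum-free triples}
\begin{definition}
Measurable functions $e,e',e''\colon\R\to[0,1]$ form a \emph{zero-sum-free triple} if the following holds for almost every $(x,y)$. If $e(x)$, $e'(y)$, and $e''(-x-y)$ are all positive, then their sum is at most $1$.
\end{definition}

The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{l:A}
Let $(e_1,e_2,e_0)$ be zero-sum-free. Assume that $e_0$ vanishes outside $[0,2]$, and that $e_1=e_2=e_0$ on $[0,2]$. Put $\psi_k(x):=\int_0^x(e_k-\frac13)$. Then there is $k\in\{1,2\}$ such that
\[ \min\{\psi_0(u):u\in[0,2],\ u\ge-x/2\}\le\psi_k(x),\qquad x\in[-1,2]. \]
\end{lemma}

\begin{lemma}\label{l:B}
Let $(e_*,e_*,e)$ be zero-sum-free, and let $u\in[0,\frac12)$. If $\int_u^ve_*\ge(v-u)/3$ for all $v\in[u,1-u]$, then
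\[ \int_u^{1-u}e_*+2\int_{-1}^{-2u}e\le1-2u. \]
\end{lemma}

\section{Wave packet estimates}\label{s:packets}

Changing $\xi$ by $O((\lambda\rho)^{-1})$ and $s$ by $O((\lambda\rho^2)^{-1})$ changes $U_\rho f(x,\xi,s)$ by a bounded factor, since the extra phase can be absorbed into $\chi$. Next, suppose that $\|\chi_j\|_\rho\lesssim1$, and that the numbers $\tau_j$ are $\rho^{-1}$-separated. Plancherel and Cauchy--Schwarz, with the weights $1+\rho^2|\tau-\tau_j|^2$, give
\begin{equation}\label{synthesis}
\Big\|\sum_jc_j\chi_je^{i\tau_j(\cdot)}\Big\|_2^2\lesssim\rho\sum_j|c_j|^2.
\end{equation}
By duality, if the $\xi_j$ are $(\lambda\rho)^{-1}$-separated and the $s_j$ lie within $O((\lambda\rho^2)^{-1})$ of each other, then
\begin{equation}\label{bessel}
\sum_jU_\rho f(x,\xi_j,s_j)^2\lesssim\rho\int_{x-\rho}^{x+\rho}|f|^2.
\end{equation}

Let $\lambda^{-1/2}\le\rho'\le\rho\le1$. The \emph{children} of $(x,\xi,s)$ are the jets $(x',\xi+s(x'-x),s)$ with $x'\in\rho'\Z$ and $|x'-x|\le2\rho$. Tile the $(\xi,s)$-plane by rectangles $\mathbf R$ of dimensions $(\lambda\rho')^{-1}\times(\lambda\rho^2)^{-1}$. As $(\xi,s)$ varies in $\mathbf R$, the value of $U_{\rho'}f$ at the child above $x'$ stays comparable to its value for the centre of $\mathbf R$. For dyadic $A$, let $\mathcal C(x,\mathbf R,A)$ be the set of $x'$ for which the latter value lies in $(A/2,A]$.

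\begin{lemma}\label{l:step}
Let $|f|\le1$. To every jet $\mathbf j\in\{x\}\times\mathbf R$ with $U_\rho f(\mathbf j)\ge\lambda^{-O(1)}$, one can assign a dyadic number $A$ so that the following hold with $m:=|\mathcal C(x,\mathbf R,A)|$.
\begin{enumerate}
\item[(i)] $U_\rho f(\mathbf j)\lessapprox mA$.
\item[(ii)] If jets in $\{x\}\times\mathbf R$ have the same $A$, and their frequencies are $(\lambda\rho)^{-1}$-separated, then $\sum_{\mathbf j}U_\rho f(\mathbf j)^2\lessapprox(\rho/\rho')mA^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\{\psi_{x'}\}$ be the partition of unity by hat functions on the grid $\rho'\Z$, written in the variable $t$. Take a nearly optimal $\chi_{\mathbf j}$ in the definition of $U_\rho f(\mathbf j)$, and split the integral using the hats. Since $\|\psi_{x'}\chi_{\mathbf j}\|_{\rho'}\lesssim1$, each term is controlled by $U_{\rho'}f$ at the corresponding child. Only $O(\log\lambda)$ values of $A$ matter. We choose $A$ so that the sum $v_{\mathbf j}$ of the terms with $x'\in\mathcal C:=\mathcal C(x,\mathbf R,A)$ satisfies $|v_{\mathbf j}|\gtrapprox U_\rho f(\mathbf j)$. This gives (i).

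For (ii), factor out the phase of the centre of $\mathbf R$, and absorb the remaining quadratic phase into $\chi_{\mathbf j}$. Let $\sum|c_{\mathbf j}|^2=1$ and $\Psi:=\sum c_{\mathbf j}\chi_{\mathbf j}e^{i\tau_{\mathbf j}t}$, where $\tau_{\mathbf j}=O(1/\rho')$ are the remaining frequencies. Then
\[ \Big|\sum c_{\mathbf j}v_{\mathbf j}\Big|\le A\sum_{x'\in\mathcal C}\|\psi_{x'}\Psi\|_{\rho'}\lesssim Am^{1/2}\|\Psi\|_{\rho'}. \]
Finally, $\|\Psi\|_{\rho'}^2\lesssim\rho/\rho'$. To see this, use the triangle inequality for the $O(\rho/\rho')$ terms of $\Psi'$ containing $\chi_{\mathbf j}'$, and use \eqref{synthesis} for the rest.
\end{proof}

\section{Branching functions}\label{s:branching}

We first restate Theorem \ref{t:bilinear} in terms of exponents.

\begin{proposition}\label{p:main}
Let $\lambda\to\infty$ along a sequence. For each $\lambda$, let $f_1,f_2$ be supported in a fixed bounded interval, with $|f_k|\le1$. Let $X\subset K$ contain at most one point of each $(1,1)$-box. Assume that $|X|\approx r^{-\mathbf h}$, $\|f_k\|_2^2\approx r^{\mu_k}$, and $V_k^2\approx r^{1+\mathbf m_k}$ on $X$. Then, for at least one $k\in\{1,2\}$,
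\[ 2\mathbf h+1\le\mathbf m_1+\mathbf m_2+\mathbf m_k-\tfrac23(\mu_1+\mu_2+\mu_k). \]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:bilinear} assuming Proposition \ref{p:main}]
Suppose that the theorem fails for some $\epsilon$ along a sequence $\lambda\to\infty$. The parts of $f_k$ where $|f_k|\notin[\lambda^{-10},\lambda^{10}]$ are negligible, and so is the part of $K$ where $\min V_k\le\lambda^{-3}$. By dyadic pigeonholing, we may replace $f_k$ by $C\|\tilde f_k\|_2^{-2/3}\tilde f_k$, where $\frac12\le|\tilde f_k|\le1$ on its support. We may also restrict the integral to a set where both $V_k$ are constant up to a factor $2$. Let $X$ contain one point of this set from each $(1,1)$-box which it meets.

Along a subsequence, $\tilde f_1,\tilde f_2,X$ satisfy the hypotheses of the proposition. The boxes have volume $\lesssim r^4$. So, for either $k$, the integral is
\[ \lessapprox r^{4-\mathbf h}\,r^{(3+\mathbf m_1+\mathbf m_2+\mathbf m_k)/2}\,r^{-(\mu_1+\mu_2+\mu_k)/3}. \]
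For one $k$ this is at most $r^6=\lambda^{-2}$, a contradiction.
\end{proof}

The proof of Proposition \ref{p:main} runs until the end of Section \ref{s:end}. Fix an even integer $n$, and let $\Delta:=1/n$. Unless stated otherwise, $a,b,c,\beta$ are multiples of $\Delta$, and $\alpha\in[0,1]$ is a multiple of $2\Delta$. Implicit constants may depend on $n$, except in the notation $O(\Delta)$. We first let $\lambda\to\infty$ along a subsequence on which all the exponents below converge. Only afterwards do we let $n\to\infty$.

\subsection*{Step 1: Two trees}
Fix $w\in X$ and $k\in\{1,2\}$. The hat decomposition with $\rho=\rho'=r$ shows that $U_rf_k\gtrsim V_k(w)$ at some child of $\kappa_k(w)$. This child is the root of a tree, and has level $1$. To a node of level $b<\frac32$, apply Lemma \ref{l:step} with $\rho=r^b$ and $\rho'=r^{b+\Delta}$. Its successors, of level $b+\Delta$, are the $m$ children above $\mathcal C(x,\mathbf R,A)$.

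A \emph{sample} consists of a point $w\in X$ and a maximal branch in each of its two trees. Choose $w$ uniformly, and descend both trees uniformly at random. With probability $\gtrapprox1$, the dyadic sizes of $A$, $m$, and $U_\rho f_k$ at all levels take one fixed set of values. Let $\Omega_0$ be the set of these samples. Then $|\Omega_0|\approx|X|\prod m$, where the product is over all levels of both trees. Define $M_k(\alpha)$ by
\[ (U_\rho f_k)^2\approx\rho\,r^{M_k(\alpha)}\quad\text{at the nodes with }\rho=r^{(3-\alpha)/2}. \]
In particular, $M_k(1)\le\mathbf m_k$.

We attach a point $w^*$ to each sample. Starting from $w$, move along the fibre of $\pi_2$ and then along the fibre of $\pi_1$, until $x_1$ and $x_2$ equal the positions of the two last nodes. The point $w^*$ is $(1,1)$-close to $w$. Through $w^*$, the partitions $\cB(a,b,c)$ and $\cI_k(t)$ become partitions of $\Omega_0$. For $a\le1\le b\le\frac32$ and $c\le2$, two samples are $(a,b,c)$-close if and only if their level $b$ nodes in the first tree satisfy \eqref{straight}. The symmetric statement holds for the second tree.

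\subsection*{Step 2: Uniformisation}
Consider these partitions, the partitions by $w$ and by initial parts of the branches, and all their joins. Say there are $J$ of them. Pigeonhole the dyadic sizes of the $J$ classes containing a sample, keeping a proportion $\theta\gtrapprox1$ of $\Omega_0$. Then repeatedly delete any class which retains less than the proportion $\theta/(2J)$ of its original size. The remaining set $\Omega$ has $|\Omega|\approx|\Omega_0|$. In each partition of $\Omega$, all classes have the same size up to $\approx$.

Let $H$ denote the limit of Shannon entropy on $\Omega$, divided by $\log(1/r)$. Then every class of $\mathcal A'$ meets $\approx r^{-H(\mathcal A\mid\mathcal A')}$ classes of $\mathcal A$. Since $|\Omega|\approx|X|\prod m$, the chain rule forces $H(w)=\mathbf h$. It also shows that if $m\approx r^{-y}$ at level $b$ of the first tree, then
\begin{equation}\label{fresh}
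H\big(\cI_1(b+\Delta)\mid w,\cI_1(b)\big)=y.
\end{equation}

\subsection*{Step 3: Entropy inequalities}
Let $\cD:=\{(a,b):a,b\ge0,\ a+2b\le3,\ 2a+b\le3\}$. Define the \emph{branching function} $h(a,b):=H(\cB(a,b))$, and
\begin{gather*}
P(a,b):=H(\cI_2(a+\Delta)\mid\cB(a,b)),\qquad Q(a,b):=H(\cI_1(b+\Delta)\mid\cB(a,b)),\\
R(a,b):=h(a+\Delta,b)-h(a,b)-P(a,b).
\end{gather*}
Then $h(1,1)=\mathbf h$. We have $P,Q,R\in[0,\Delta]$, where the bound for $R$ comes from \eqref{distance}. By this and its symmetric version, $h$ is $2$-Lipschitz in each variable. Conditioning reduces entropy, so $P$ is non-increasing in $b$, and $Q$ is non-increasing in $a$. By \eqref{determine},
\begin{equation}\label{square}
h(a+\Delta,b)+Q(a+\Delta,b)=h(a,b+\Delta)+P(a,b+\Delta),
\end{equation}
since both sides equal $H(\cB(a+\Delta,b+\Delta,a+b+\Delta))$.

For $a<1$, let $E_1(a):=P(a,b)$, where $b$ is maximal with $(a,b)\in\cD$. Define $E_2$ symmetrically from $Q$, and put $\Theta_k(\alpha):=\sum_{a<\alpha}E_k(a)$. The boxes on the two slanted sides of $\cD$ correspond to wave packets. We write
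\[ \cW_1(\alpha):=\cB(\alpha,\tfrac{3-\alpha}2),\qquad\cW_2(\alpha):=\cB(\tfrac{3-\alpha}2,\alpha),\qquad\ell_k(\alpha):=M_k(\alpha)-H(\cW_k(\alpha)). \]

\begin{lemma}\label{l:mass}
The following statements and their symmetric versions hold.
\begin{enumerate}
\item[(i)] Consider a set of samples on which $s_1$ varies by $O(r^\alpha)$ and $x_1$ by $O(r^b)$, where $b\le\frac{3-\alpha}2$. It meets $\lessapprox r^{b-M_1(\alpha)}$ boxes of $\cW_1(\alpha)$.
\item[(ii)] $h(0,b)+\ell_1(0)\ge b$ for $b\le\frac32$.
\item[(iii)] The function $\ell_1+\Theta_1$ is non-decreasing, and at least $\mu_1$.
\item[(iv)] Let $1\le b<\frac32$ and $\alpha=3-2b-2\Delta$. Then, whenever $(a,b)\in\cD$,
\[ M_1(\alpha+2\Delta)-M_1(\alpha)\ge\Delta-Q(\alpha+\Delta,b)-Q(a,b). \]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), pick one sample from each box, and apply \eqref{bessel} to the nodes with $\rho=r^{(3-\alpha)/2}$. Sum over their positions, and use $|f_1|\le1$. An $(0,b)$-box meets $\approx r^{h(0,b)-H(\cW_1(0))}$ boxes of $\cW_1(0)$, so (ii) follows from (i). The same argument on all of $\Omega$, with $\|f_1\|_2^2\approx r^{\mu_1}$, gives $\ell_1(0)\ge\mu_1$.

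Let $b,\alpha$ be as in (iv), and let $y$ be as in \eqref{fresh}. The point $w$ and $\cI_1(b)$ determine $\cB(a,b)$, so $y\le Q(a,b)$ for all $(a,b)\in\cD$. Lemma \ref{l:step}(i) says that $M_1(\alpha+2\Delta)-M_1(\alpha)\ge\Delta-2y$. This proves (iv).

Let $c:=3-b-\Delta$ and $\mathcal R:=\cB(\alpha+2\Delta,b,c)$. A box of $\mathcal R$ corresponds to $O(1)$ pairs $(x,\mathbf R)$ at level $b$. So Lemma \ref{l:step}(ii) gives
\[ H(\cW_1(\alpha+2\Delta))-H(\mathcal R)\le M_1(\alpha+2\Delta)-M_1(\alpha)+y. \]
On the other hand,
\[ H(\mathcal R)+y\le H(\cB(\alpha+2\Delta,b+\Delta,c))\le H(\cW_1(\alpha))+P(\alpha,b+\Delta)+P(\alpha+\Delta,b). \]
The first inequality follows from \eqref{fresh}. For the second, start from $\cW_1(\alpha)=\cB(\alpha,b+\Delta)$ and refine $x_2$ twice. The last two terms are $E_1(\alpha)$ and $E_1(\alpha+\Delta)$. Adding the two displays completes the proof of (iii).
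\end{proof}

\subsection*{Step 4: The function $N$}
For $c\in[0,2]$, let $\alpha(c):=(2c-3)_+$. The line $a+b=c$ meets $\cD$ in the segment $a,b\ge\alpha(c)$. For $(a,b)\in\cD$, with $c=a+b$ and $\alpha=\alpha(c)$, put
\[ S_1(a,b):=\ell_1(\alpha)-\sum_{\alpha\le a'<a}P(a',c-a'),\qquad S_2(a,b):=\ell_2(\alpha)-\sum_{\alpha\le b'<b}Q(c-b',b'). \]
The function $S_1$ is non-decreasing in $b$. Indeed, the summands do not increase. When $\alpha$ grows by $2\Delta$, the two discarded summands are $E_1(\alpha)$ and $E_1(\alpha+\Delta)$, and Lemma \ref{l:mass}(iii) applies. Likewise, $S_2$ is non-decreasing in $a$. By \eqref{square}, the quantity
\[ N(c):=h(a,b)+S_1(a,b)+S_2(a,b) \]
depends only on $c=a+b$. Informally, $r^{N(c)}$ is the total mass of the pairs of wave packets which are incident at thickness $r^c$. We have $N(2)=M_1(1)+M_2(1)-\mathbf h$.

For $\beta\in[1,\frac32]$ and $c\in[\beta,3-\beta]$, we also define $N_\beta(c):=N(c)-S_2(c-\beta,\beta)$. The increments of $N_\beta$ are at most those of $N$. By the definitions and Lemma \ref{l:mass}(ii),
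\begin{equation}\label{Nbeta}
N_\beta(\beta)\ge\beta\qquad\text{and}\qquad N_\beta(3-\beta)=M_1(3-2\beta).
\end{equation}

\begin{lemma}\label{l:increments}
Let $(a,b)\in\cD$. Let $N_*=N$, or $N_*=N_\beta$ with $\beta\le b$. Then
\begin{align*}
N_*(a+b+\Delta)-N_*(a+b)&\ge R(a,b)&&\text{if }(a+\Delta,b),(a,b+\Delta)\in\cD,\\
N_*(3-b)-N_*(3-b-\Delta)&\ge\Delta-Q(a,b)&&\text{if }1\le b<\tfrac32.
\end{align*}
For $N_*=N$, the symmetric version of the second inequality also holds.
\end{lemma}

\begin{proof}
The difference $N_*(a+b)-h(a,b)-S_1(a,b)$ is non-decreasing in $a$. It thus suffices to bound the increments of $h+S_1$ in $a$. The first inequality follows from
\[ S_1(a+\Delta,b)=S_1(a,b+\Delta)-P(a,b+\Delta)\ge S_1(a,b)-P(a,b). \]
For the second, let $\alpha=3-2b-2\Delta$. At $(\alpha+2\Delta,b)$, the function $h+S_1$ equals $M_1(\alpha+2\Delta)$. At $(\alpha+\Delta,b)$, it equals $M_1(\alpha)-Q(\alpha+\Delta,b)$ by \eqref{square}. Now apply Lemma \ref{l:mass}(iv).
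\end{proof}

In particular, $N$ and $N_\beta$ are non-decreasing. Define a step function on $[0,2)$ by
\begin{equation}\label{e0}
e_0^n(u):=\Big(1-\frac{N(c)-N(c-\Delta)}\Delta\Big)_+,\qquad u\in[2-c,2-c+\Delta).
\end{equation}
For $k=1,2$, let $e_k^n:=E_k(a)/\Delta$ on $[a-1,a-1+\Delta)$ for $0\le a<1$, and let $e_k^n:=e_0^n$ on $[0,2)$. All three functions vanish elsewhere. Under the conditions of Lemma \ref{l:increments} where these are needed, we obtain
\begin{equation}\label{densities}
e_1^n(a-1)\le\frac{P(a,b)}\Delta,\qquad e_2^n(b-1)\le\frac{Q(a,b)}\Delta,\qquad e_0^n(2-a-b-\Delta)\le1-\frac{R(a,b)}\Delta.
\end{equation}

\section{Incidence estimates}\label{s:incidence}

\subsection{The two-ends estimate}
\begin{proposition}\label{p:twoends}
Let $c\in[0,2]$, $\alpha:=\alpha(c)$, and $b:=c-\alpha$. There is $\beta\in[\alpha,b]$ such that $e_2^n=0$ on $[\alpha-1,\beta-1)$, and
\[ 3N(c)\ge2c-\beta+2\mu_1+\mu_2-\Theta_2(\alpha)+\mathcal E(c)-O(\Delta). \]
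Here $\mathcal E(c):=h(\alpha,b)+\ell_1(\alpha)-b-2\Theta_1(\alpha)$.
\end{proposition}

\begin{proof}
Let $\beta$ be the least $b'\in[\alpha,b)$ with $Q(c-b',b')>0$, or $\beta:=b$ if there is none. The claim about $e_2^n$ follows from \eqref{densities}. Put $D:=\sum_{\beta\le b'<b}Q(c-b',b')$, so that $N(c)=h(\alpha,b)+\ell_1(\alpha)+\ell_2(\alpha)-D$. Since $\ell_k\ge\mu_k-\Theta_k$, it suffices to prove that
\begin{equation}\label{goalD}
\tfrac32D\le h(\alpha,b)+\ell_2(\alpha)-(c-\beta)+\tfrac12(b-\beta)+O(\Delta).
\end{equation}

Fix an $(\alpha,\beta)$-box $\mathbf B$ meeting $\Omega$, and rescale it by Lemma \ref{l:rescale}. Let $h_0:=h(\alpha,\beta)$ and $\delta\sim r^{b-\beta}$. The box $\mathbf B$ meets $\gtrapprox r^{h_0-H(\cW_2(\alpha))}$ boxes of $\cW_2(\alpha)$, and $s_2$ varies by $O(r^\alpha)$ on it. By Lemma \ref{l:mass}(i) for the second tree, $\mathbf B$ contains
\begin{equation}\label{curves}
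\gtrapprox r^{h_0+\ell_2(\alpha)-(c-\beta)}
\end{equation}
samples whose $x_2$-coordinates are $Cr^{c-\beta}$-separated. By \eqref{distance}, their functions form a Katz--Tao $(\delta,1)$-set $\cF$. If $b-\beta\le\Delta$, then \eqref{goalD} follows from $|\cF|\lesssim\delta^{-1}$. So we assume that $b-\beta>\Delta$.

Let $\omega_\beta$ be one of these samples, with function $g\in\cF$. We build chains $\omega_\beta,\omega_{\beta+\Delta},\dots,\omega_b$ in $\Omega$. Given $\omega_{b'}$, choose $\omega_{b'+\Delta}$ in the same $(c-b',b')$-box. We allow $\approx r^{-Q(c-b',b')}$ choices, whose $x_1$-coordinates are $Cr^{b'+\Delta}$-separated, with $C$ large. The endpoints $\omega_b$ then have $\approx r^{-D}$ different $x_1$-coordinates, and these are $r^b$-separated. An interval of length $r^{\beta+\Delta}$ contains a proportion $\lessapprox r^{Q(c-\beta,\beta)}$ of them.

Along a chain, $|\pi_2(\omega_{b'})-\pi_2(\omega_\beta)|\lesssim r^{c-b'}$ and $|\pi_1(\omega_{b'+\Delta})-\pi_1(\omega_{b'})|\lesssim r^{b'}$. Induction and \eqref{fourpoint} give $|F(\pi_1(\omega_b),\pi_2(\omega_\beta))|\lesssim r^c$. So the rescaled endpoints lie within $O(\delta)$ of the graph of $g$. Let $\cP(g)$ consist of the $\delta$-squares on this graph with the same abscissae.

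All the endpoints lie in $O(1)$ boxes of $\cB(\alpha,\beta)$. Lemma \ref{l:rescale} therefore gives $|\cP|\lessapprox r^{h_0-h(\alpha,b)}$. Since $Q(c-\beta,\beta)>0$, Theorem \ref{t:twoends} applies with $\delta^{\epsilon_1}\sim r^\Delta$, and yields
\[ r^{h_0-h(\alpha,b)}\gtrapprox r^{\Delta/2}\,r^{(b-\beta)/2}\,r^{-3D/2}\,|\cF|. \]
Together with \eqref{curves}, this proves \eqref{goalD}.
\end{proof}

\subsection{Short windows of scales}
We now let $n\to\infty$. Along a subsequence, $h$ converges uniformly to a Lipschitz function $\bar h$ on $\cD$. The step functions $P/\Delta$, $Q/\Delta$, $R/\Delta$, and $e_k^n$ converge weak-$*$ to functions $\bar P$, $\bar Q$, $\bar R$, and $e_k$ with values in $[0,1]$. By the definition of $R$ and \eqref{square},
\[ \partial_a\bar h=\bar P+\bar R\qquad\text{and}\qquad\partial_b\bar h=\bar Q+\bar R\qquad\text{a.e. on }\cD. \]

\begin{proposition}\label{p:local}
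At almost every point of $\cD$ where $\bar P,\bar Q>0$,
\begin{equation}\label{locallaw}
\bar R\ge\min\{1,\bar P+\bar Q\}.
\end{equation}
Moreover, the triple $(e_1,e_2,e_0)$ is zero-sum-free.
\end{proposition}

\begin{proof}
Consider an interior point of $\cD$ which is a Lebesgue point of $\bar Q$, and at which $\bar h$ is differentiable with the derivatives above. Below, $\bar P,\bar Q,\bar R$ are the values at this point. Fix a small $t>0$, then take $n$ large, and then $\lambda$ large. Round $t$ and the point to the grid, and call the latter $(a,b)$. Uniformly for $0\le t'\le t$,
\begin{equation}\label{linear}
\begin{split}
h(a+t',b)-h(a,b)&=(\bar P+\bar R)t'+o(t),\\
h(a,b+t')-h(a,b)&=(\bar Q+\bar R)t'+o(t).
\end{split}
\end{equation}
For every $a'\ge a+t$, the chain rule gives
\[ H\big(\cI_1(b+t')\mid\cB(a+t,b)\big)\ge\sum_{b\le b'<b+t'}Q(a',b'). \]
Averaging over $a'\in[a+t,a+2t]$, we see that the left side is at least $\bar Qt'-o(t)$.

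Rescale an $(a,b)$-box $\mathbf B$ meeting $\Omega$, and let $\delta\sim r^t$. Let $\cF$ contain the function of one sample from each $(a+t,b)$-box meeting $\mathbf B\cap\Omega$. Its transversality constant does not depend on $t$ or $n$. By \eqref{linear} and uniformity, $\cF$ is a $(\delta,\bar P+\bar R,\delta^{-o(1)})$-set, where $o(1)\to0$ as $t\to0$.

The samples of $\mathbf B$ in the box of $g\in\cF$ give points within $O(\delta)$ of the graph of $g$. Let $\cP(g)$ consist of the squares on this graph with the same abscissae. By the entropy bound above, $\cP(g)$ is a $(\delta,\bar Q,\delta^{-o(1)})$-set. By \eqref{linear}, $|\cP|\le\delta^{-\bar Q-\bar R-o(1)}$. Apply Theorem \ref{t:furstenberg} and let $t\to0$, to find
\[ \bar R\ge\min\big\{\bar P+\bar R,\ \tfrac12(\bar P+\bar Q+\bar R),\ 1\big\}. \]
Since $\bar P>0$, this implies \eqref{locallaw}.

The inequalities \eqref{densities} pass to the limit. Write $(a,b)=(1+x,1+y)$ and $z=-x-y$. Then $\cD$ is the region where $x,y\ge-1$ and $z\ge\max\{x,y\}$. There the zero-sum-free condition follows from \eqref{locallaw}. If instead $0\le z<y$, exchange $y$ and $z$, using $e_2=e_0$ on $[0,2]$. The case $0\le z<x$ is symmetric. In the remaining cases one of the three functions vanishes.
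\end{proof}

\section{Proof of Proposition \ref{p:main}}\label{s:end}

Apply Lemma \ref{l:A} to $(e_1,e_2,e_0)$. By symmetry, we may assume that it gives $k=2$. Let $\Theta:=\int_{-1}^0e_2=\lim_n\Theta_2(1)$. Let $b_0\in[0,3]$ be maximal such that $e_2=0$ a.e.\ on $[-1,b_0-1]$. Choose $u$ minimising $\psi_0$ over $[0,2]\cap[\frac{1-b_0}2,\infty)$. The lemma gives
\begin{equation}\label{valley}\psi_0(u)\le\psi_2(b_0-1)=\tfrac13-\Theta-\tfrac13b_0.
\end{equation}
Choose grid points $c\to2-u$, with $c\le\frac32$ if $u\ge\frac12$. Let $\alpha,b,\beta$ be as in Proposition \ref{p:twoends}. In this section, $o(1)$ refers to $n\to\infty$. Since $\alpha\to(1-2u)_+\le b_0$, we have $\Theta_2(\alpha)=o(1)$. The maximality of $b_0$ then gives $\beta\le b_0+o(1)$.

We claim that $\mathcal E(c)\ge-o(1)$. For $u\ge\frac12$, this is Lemma \ref{l:mass}(ii). Assume that $u<\frac12$, so that $b=3-c\to1+u$. Define $e_*^n$ on $[b-1,2-b)$ by \eqref{e0}, with $N_b$ in place of $N$, and let it vanish elsewhere. Let $e_*$ be a weak-$*$ limit along a further subsequence.

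Lemma \ref{l:increments} for $N_b$ and \eqref{locallaw} show that $(e_*,e_*,e_1\mathbf 1_{[-1,0]})$ is zero-sum-free, exactly as in Proposition \ref{p:local}. Also, $e_*\ge e_0$ on $[u,1-u]$, and $\psi_0(v)\ge\psi_0(u)$ for $v\in[u,2]$. So Lemma \ref{l:B} applies. With \eqref{Nbeta}, it gives
\[ M_1(\alpha)-b\ge N_b(3-b)-N_b(b)\ge\int_u^{1-u}(1-e_*)-o(1)\ge2\Theta_1(\alpha)-o(1). \]
Since $M_1(\alpha)=h(\alpha,b)+\ell_1(\alpha)$, the claim follows.

By \eqref{e0}, $N(2)-N(c)\ge\frac23u-\psi_0(u)-o(1)$. Adding the bound of Proposition \ref{p:twoends}, and using \eqref{valley}, we find
\begin{align*}
M_1(1)+M_2(1)-\mathbf h=N(2)&\ge\tfrac23(2-u)-\tfrac13b_0+\tfrac23\mu_1+\tfrac13\mu_2+\tfrac23u-\psi_0(u)-o(1)\\
&\ge1+\Theta+\tfrac23\mu_1+\tfrac13\mu_2-o(1).
\end{align*}
Lemma \ref{l:mass}(iii) gives $M_2(1)-\mathbf h\ge\mu_2-\Theta-o(1)$. We add these two inequalities, use $M_k(1)\le\mathbf m_k$, and let $n\to\infty$:
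\[ \mathbf m_1+2\mathbf m_2-2\mathbf h\ge1+\tfrac23(\mu_1+2\mu_2). \]
This proves Proposition \ref{p:main}, and with it Theorems \ref{t:bilinear} and \ref{t:main}. \qed

\section{Proof of Theorem \ref{t:osc}}\label{s:proofOsc}

Write $w=(x_1,x_2,x_3)$ and $\mathfrak d:=\phi_{12}\phi_{13}\phi_{23}$. For $\{k,l,m\}=\{1,2,3\}$, put
\[ \nu_k:=1/\phi_{lm},\qquad\xi_k:=-\phi_k,\qquad s_k:=\mathfrak d\nu_k^2-\phi_{kk}. \]
Then $\operatorname{Hess}\phi+\operatorname{diag}(s_1,s_2,s_3)=\mathfrak d\,\nu\nu^T$, and so $\vartheta_k=-\mathfrak d\nu_k\vartheta$. By non-degeneracy, any two of the maps $\kappa_k=(x_k,\xi_k,s_k)$ form a contact pair on a compact neighbourhood $K$ of $\spt\eta$. With $q_w(t):=\frac12\mathfrak d(w)(\nu(w)\cdot t)^2$, Taylor's formula reads
\begin{equation}\label{taylor3}
\phi(w+t)-q_{w+t}(t)=\phi(w)-\sum_k\big(\xi_kt_k+\tfrac12s_kt_k^2\big)+O(|t|^3).
\end{equation}

Let $\chi\ge0$ be a bump on $[-\frac12,\frac12]^3$ with $\chi(0)>0$, and set
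\[ c_\lambda(w):=\lambda^{1/2}r^{-2}\int\chi(t/r)e^{-i\lambda q_w(t)}\,dt. \]
Apply stationary phase in the direction $\nu$, with the large parameter $\lambda r^2$. For large $\lambda$, this shows that $|c_\lambda|\sim1$ and that all derivatives of $c_\lambda$ are bounded. By Fubini,
\[ T_\lambda=\lambda^{1/2}r^{-2}\iint e^{i\lambda(\phi(w+t)-q_{w+t}(t))}\chi(t/r)\frac{\eta(w+t)}{c_\lambda(w+t)}\prod_kf_k(x_k+t_k)\,dt\,dw. \]
Now \eqref{taylor3}, \eqref{product}, and \eqref{trilinear} give
\[ |T_\lambda|\lesssim\lambda^{1/2}r^{-2}\int_KV_1V_2V_3\lesssim_\epsilon\lambda^{-5/6+\epsilon}\prod_k\|f_k\|_3. \]
This covers $p\ge3$. H\"ormander's theorem \cite{Hor} gives the decay $\lambda^{-1/2}$ on $L^2\times L^2\times L^1$ and its permutations, hence for $p=\frac32$. Interpolation covers $\frac32\le p\le3$.

For sharpness, take the functions of example (1) in Section \ref{s:deduction}. By \eqref{taylor3} and stationary phase in the direction $\nu$, they satisfy $|T_\lambda|\gtrsim\lambda^{-1/2}r^2$. Hence $\gamma\le\frac76-\frac1p$. Superposing $\sim1/r$ copies as in example (2) gives bounded functions with $|T_\lambda|\gtrsim\lambda^{-1/2}r$. Hence $\gamma\le\frac56$. \qed

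\begin{remark}\label{r:generic}
Let $\phi$ be analytic, and suppose that $\vartheta\wedge d\vartheta\equiv0$. By the Frobenius theorem, $\vartheta$ has an integral surface. On this surface, $d\xi_k=s_k\,dx_k$ and $dx_k\neq0$, so locally $\phi_k$ is a function $h_k'(x_k)$ of $x_k$ alone. Thus $\phi$ is rank one degenerate.
\end{remark}

\appendix
\section{Proofs of Lemmas \ref{l:A} and \ref{l:B}}\label{app}

We use Mann's theorem \cite{Mann} in the following form, see also \cite{Dys}. Let $A,B$ be sets of non-negative integers containing $0$, and let $0<\gamma\le1$. If $|A\cap[1,m]|+|B\cap[1,m]|\ge\gamma m$ for $m=1,\dots,d$, then $|(A+B)\cap[1,d]|\ge\gamma d$.

The same statement holds for compact sets $A,B\subset[0,\infty)$ containing $0$, with Lebesgue measure on $[0,m]$ and real $m\in[0,d]$. Indeed, apply the theorem to $\lceil jA\rceil$ and $\lceil jB\rceil$, whose sum lies in $j(A+B)+[0,2]$, and let $j\to\infty$.

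Call $x$ \emph{active} for $e$ if $\int_x^{x+t}e>0$ for all $t>0$.

\begin{lemma}\label{l:mann}
Let $(e,e',e'')$ be zero-sum-free. Let $x$ be active for $e$, let $y$ be active for $e'$, and put $z:=-x-y$. If $\gamma>0$ and
\[ \int_x^{x+m}e+\int_y^{y+m}e'\ge\gamma m,\qquad0\le m\le d, \]
then $\int_{z-d}^ze''\le(1-\gamma)_+d$.
\end{lemma}

\begin{proof}
Set each function to zero outside its Lebesgue points. The zero-sum-free condition then holds at every point. Let
\[ A_j:=\{t:\dist(jt-\tfrac16,\Z)<e(t)/2\}, \]
and define $A_j',A_j''$ likewise. If $t+t'+t''=0$, the three distances add up to at least $\frac12$. Hence $0\notin A_j+A_j'+A_j''$. As $j\to\infty$, the indicator functions converge weak-$*$ to $e,e',e''$. Replace the sets by compact subsets, keeping this convergence.

Fix $0<\gamma'<\min\{\gamma,1\}$. Let $m_j\in[0,d]$ minimise
\[ |A_j\cap[x,x+m]|+|A_j'\cap[y,y+m]|-\gamma'm. \]
Then $m_j\to0$. Let $x_j$ be the first point of $A_j$ in $[x+m_j,\infty)$, and define $y_j\in A_j'$ similarly. Since $x$ and $y$ are active, $x_j\to x$ and $y_j\to y$. The non-negative parts of $A_j-x_j$ and $A_j'-y_j$ satisfy Mann's hypothesis with $\gamma'$ on $[0,d-m_j]$. So $A_j''$ misses a subset of $-x_j-y_j-[0,d-m_j]$ of measure at least $\gamma'(d-m_j)$. Let $j\to\infty$, and then $\gamma'\to\min\{\gamma,1\}$.
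\end{proof}

\begin{proof}[Proof of Lemma \ref{l:A}]
It suffices to prove the lemma with $\psi_k(x)=\int_0^x(e_k-\theta)$, where $\theta=\frac13+\epsilon$, and to let $\epsilon\downarrow0$. These functions have slopes in $[-\theta,2\theta]$. Lemma \ref{l:mann} now takes the following form. If $x,y$ are active for $e_1,e_2$, and
\[ \psi_1(x+m)-\psi_1(x)+\psi_2(y+m)-\psi_2(y)\ge\tau m,\qquad0\le m\le d, \]
with $\tau\ge0$, then
\begin{equation}\label{drop}
\psi_0(z)\le\psi_0(z-d)-\min\{\tau+3\epsilon,\theta\}\,d,\qquad z=-x-y.
\end{equation}
Write $\underline\psi(z):=\min_{[0,z]}\psi_0$.

\textbf{Step 1: There is $k\in\{1,2\}$ with $\psi_k\ge\underline\psi(2)$ on $[-1,2]$.} If not, the function
\[ W(x,y):=\underline\psi(-x-y)-\max\{\psi_1(x),\psi_2(y)\} \]
has a positive maximum on $[-1,0]^2$. Choose a maximiser with $x+y$ as large as possible, and let $z:=-x-y$. Note that $x,y<0$. We have $\psi_1(x+m)>\psi_1(x)$ for $0<m\le z$. This follows from the choice of the maximiser if $x+m\le0$, and from $W(x,y)>0$ otherwise. The same holds for $\psi_2$ and $y$. In particular, $x$ and $y$ are active.

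Put $\tau_1:=\epsilon+\inf_{0<m\le z}(\psi_1(x+m)-\psi_1(x))/m>0$, and choose $m_1\in(0,z]$ with $\psi_1(x+m_1)\le\psi_1(x)+\tau_1m_1$. Define $\tau_2,m_2$ likewise, and let $\tau:=\tau_1+\tau_2$. If $\tau\ge\theta$, then \eqref{drop} gives
\[ \psi_0(z)\le-\theta z\le-2\theta\min\{|x|,|y|\}\le\max\{\psi_1(x),\psi_2(y)\}, \]
contradicting $W(x,y)>0$. So $\tau<\theta$, and \eqref{drop} gives
\begin{equation}\label{drop2}
\psi_0(z)\le\psi_0(v)-\tau(z-v),\qquad0\le v\le z.
\end{equation}

If $x+m_1\le0$, then \eqref{drop2} implies $W(x+m_1,y)\ge W(x,y)+\tau_2m_1$, which is impossible. Thus $x+m_1\in(0,|y|]$, and similarly $y+m_2\in(0,|x|]$. Either $\tau_1z\le\tau|x|$ or $\tau_2z\le\tau|y|$, say the former. Taking $v=x+m_1$ in \eqref{drop2}, we get $\psi_0(z)\le\psi_1(x)+\tau_1z-\tau|x|\le\psi_1(x)$. This again contradicts $W(x,y)>0$.

\textbf{Step 2: This $k$ has the required property.} By symmetry, assume that $k=1$. The claim is trivial for $x\ge0$. Suppose that it fails at $-l\in[-1,0)$, so that $\psi_0>\psi_1(-l)$ on $[l/2,2]$. Let $a$ minimise $\psi_0$ on $[0,2]$. On $[-l,2]\times[a,2]$, consider
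\[ W(x,y):=\psi_1(x)+\psi_0(y)+\theta\,(x+l-y+a)_+. \]
By Step 1, $\psi_1(x)\ge\psi_0(a)$. By our supposition, $\psi_0(y)>\psi_1(-l)-\theta(l-2y)_+$. If $x+y\ge-a$, the last term of $W$ is at least $\theta(l-2y)_+$, and so $W(x,y)>W(-l,a)$. Every minimiser of $W$ therefore has $z:=-x-y>a$.

Choose a minimiser with $x+y$ as large as possible. Then $x$ and $y$ are active. Otherwise, one of them could be moved to the right without increasing $W$. Moreover, $W(x+m,y+m)\ge W(x,y)$ for $0\le m\le z-a$, and the last term of $W$ does not change under this shift. So \eqref{drop} applies with $\tau=0$ and $d=z-a$. It gives $\psi_0(z)<\psi_0(a)$, contradicting the choice of $a$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:B}]
Fix an integer $J\ge1$, and let $\tau_j:=2j/(3J)$ for $0\le j\le J$. Put $y_0:=u$. For $j\ge1$, let $y_j$ be the last minimiser of
\[ y\mapsto\int_u^y(e_*-\tfrac13-\tau_j),\qquad y\in[u,1-u]. \]
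By hypothesis, $y_0$ is a minimiser for $j=0$. We have $u=y_0\le y_1\le\dots\le y_J=1-u$. Write $d_j:=y_{j+1}-y_j$. The minimality of $y_{j+1}$ gives $\int_{y_j}^{y_{j+1}}e_*\le(\frac13+\tau_{j+1})d_j$.

If $d_j>0$, then $u$ and $y_j$ are active for $e_*$, and Lemma \ref{l:mann} applies with $\gamma=\frac23+\tau_j$. Hence
\[ \int_{-u-y_{j+1}}^{-u-y_j}e\le(\tfrac13-\tau_j)_+d_j\le(\tfrac13-\tfrac12\tau_j)d_j. \]
Summing over $j$ gives $\int_u^{1-u}e_*+2\int_{-1}^{-2u}e\le(1+\frac2{3J})(1-2u)$. Let $J\to\infty$.
\end{proof}

\end{document}
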